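\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{assu}[thm]{Assumption}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\al}{\mathfrak{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The Berkovich homotopy type of affine Deligne--Lusztig varieties}
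\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Berkovich space of a basic affine Deligne--Lusztig variety has contractible connected components, for every reductive group, cocharacter and parahoric level. This determines the homotopy type and the weight-zero cohomology of uniformized basic loci of Shimura varieties. We also treat several non-basic cases, and minuscule $p$-adic period domains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $F$. To a cocharacter $\mu$, an element $b\in G(\breve F)$ and a parahoric level $K$ one attaches the affine Deligne--Lusztig variety $X(\mu,b)_K$. These varieties describe isogeny classes in the special fibers of Shimura varieties and of moduli of shtukas. When $b$ is basic they uniformize the basic locus \cite{rz}, and they carry an action of $J(F)$, where $J$ is an inner form of $G$.

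In a few cases their global shape is well understood. The basic variety is then a union of classical Deligne--Lusztig varieties, which meet according to the Bruhat--Tits building of $J$ (see \cite{vw,gh-cox}). These cases form a short list, determined in \cite{ghn}. It excludes, for instance, the supersingular locus of the Siegel modular variety of genus $g\geq3$. For arbitrary data one knows the set of connected components, by \cite{vieh,ckv,hz} and finally \cite{glx}. As far as we know, the higher connectivity of the pattern in which the irreducible components meet had not been determined outside that list.

We measure this pattern by the Berkovich space $X^{\an}$, taken over $\overline{\F}_q$ with its trivial absolute value. For a projective variety with simple normal crossings it has the homotopy type of the dual complex. For any projective variety, its cohomology is the weight-zero part of $\ell$-adic cohomology \cite{berk-tate}. Our main result is the following (see Theorems \ref{basic}, \ref{large} and \ref{pdiv}).

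\begin{thm}\label{mainin}
The connected components of $X(\mu,b)_K^{\an}$ are contractible in each of the following cases.
\begin{enumerate}[(i)]
\item The element $b$ is basic, and $G$, $\mu$, $K$ are arbitrary.
\item The data $G$, $b$, $K$ are arbitrary, and $\mu$ is large enough with respect to $b$.
\item The group is $\GL_n$ or $\GSp_{2g}$ over $\Q_p$, $\mu$ is minuscule, $K$ is hyperspecial and $b$ is arbitrary.
\end{enumerate}
\end{thm}

The proof of (i) shows that the Bruhat--Tits stratification always survives up to homotopy. If $\mu$ is non-central on every simple factor, each component is homotopy equivalent to a closed union of Deligne--Lusztig varieties inside it, indexed by the facets of the building of $J$. Uniformized basic loci are therefore classifying spaces of $p$-arithmetic groups (see Corollary \ref{quot}). Here is the most classical case.

\begin{cor}\label{siegelin}
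Let $Y$ be a connected component of the supersingular locus of $\mathcal{A}_{g,N}\otimes\overline{\F}_p$, with $N\geq3$ prime to $p$. Then $Y^{\an}$ is a $K(\Gamma,1)$ for a cocompact lattice $\Gamma$ in a quaternionic unitary group over $\Q_p$. For $\ell\neq p$, the weight-zero part of $H^i(Y,\Q_\ell)$ is $H^i(\Gamma,\Q_\ell)$, and it vanishes unless $i=0$ or $i=\lfloor g/2\rfloor$.
\end{cor}

We also prove that minuscule $p$-adic period domains are contractible (Theorem \ref{period}). This is a short consequence of the density theorem of Gleason and Louren\c{c}o \cite{gl}, and it sharpens their theorem that these domains are connected.

Our main tool is the reduction method of Deligne and Lusztig \cite{dl}, in the affine form developed in \cite{gh-dim,hn,he}. Since the Berkovich projective line is contractible, only one of its two branches contributes to the homotopy type. This is a topological counterpart of the study of the cocenter of the $0$-Hecke algebra in \cite{hn0}.

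In Section \ref{top} we collect the topological tools, and in Section \ref{red} we carry out the reduction. Section \ref{adm} contains the combinatorics of admissible sets. In Section \ref{main} we prove Theorem \ref{mainin}, while Section \ref{appl} deals with basic loci and period domains.

\section{Berkovich spaces of ind-varieties}\label{top}

\begin{assu}
We let $\F_q$ be the residue field of $F$, of characteristic $p$. We fix an algebraic closure $k$ of $\F_q$ and endow it with the trivial absolute value.
\end{assu}

\begin{dfn}
A \emph{variety} is the perfection of a projective $k$-scheme, not necessarily irreducible. Its Berkovich space $Y^{\an}$ is that of any such scheme, as perfection does not change the topological space. An \emph{ind-variety} is the union of a sequence of varieties along closed immersions, and its Berkovich space is the colimit of theirs. A subset is \emph{bounded} if it lies in one term of the sequence. A morphism is an \emph{equivalence} if it induces a weak homotopy equivalence of Berkovich spaces. We say that $Y$ is \emph{contractible} if $Y^{\an}$ is.
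\end{dfn}

We will use the following known results.

\begin{prop}\label{known}
Let $H$ be a complete valued extension of $k$ with a countable dense subfield.
\begin{enumerate}[(i)]
\item The Berkovich space of a projective $H$-scheme is a compact, locally contractible subset of a Euclidean space. In particular it is an absolute neighborhood retract (ANR).
\item If $Y$ is a smooth connected projective $k$-scheme, then $Y_H^{\an}$ is contractible.
\item A continuous surjection of compact ANRs whose fibers are contractible ANRs is a weak homotopy equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
For (i) see \cite[Theorem 14.4.1]{hl} and \cite{hlp}. For (ii) we may assume that $H$ is perfect; see then \cite[Section 5]{berk-contr}, and \cite{thu} if the valuation is trivial. The third point is Smale's theorem \cite{smale}.
\end{proof}

By (i), closed immersions of varieties induce cofibrations. The Berkovich space of an ind-variety is thus the homotopy colimit of those of its closed subvarieties, and it has the homotopy type of a CW complex.

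\begin{prop}\label{vietoris}
Let $f\colon Y'\to Y$ be a morphism of ind-varieties for which inverse images of bounded sets are bounded. Suppose that the fiber over each point of $Y$ is a base change of the perfection of a smooth connected projective $k$-scheme. Then $f^{-1}(A)\to A$ is an equivalence for every closed ind-subvariety $A$ of $Y$.
\end{prop}

\begin{proof}
We may assume that $A$ is bounded. The completed residue field of a point of $A^{\an}$ has a countable dense subfield. Hence the fibers of $f^{\an}$ are contractible ANRs by Proposition \ref{known}(i) and (ii), and Proposition \ref{known}(iii) applies.
\end{proof}

\begin{prop}\label{glue}
Let $Y$ be an ind-variety.
\begin{enumerate}[(i)]
\item Let $A$ and $B$ be closed ind-subvarieties. If $A\cap B\subset B$ is an equivalence, then so is $A\subset A\cup B$.
\item Let $P$ be a poset in which any two elements with a common lower bound have a meet. Let $(Y_i)_{i\in P}$ be contractible closed subvarieties such that $Y_i\cap Y_j$ is $Y_{i\wedge j}$ if the meet exists, and is empty otherwise. If every bounded subset of $Y$ is covered by finitely many $Y_i$, then $Y^{\an}$ is homotopy equivalent to the order complex of $P$.
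\end{enumerate}
\end{prop}

\begin{proof}
On each bounded part, the union in (i) is a pushout along a cofibration. Passing to the colimit, $(A\cup B)^{\an}$ is a homotopy pushout, which gives (i).

For (ii), let $P'$ be a finite subset of $P$ closed under the existing meets. The union of the $Y_i^{\an}$ for $i\in P'$ is their homotopy colimit, because each inclusion $\bigcup_{j<i}Y_j^{\an}\subset Y_i^{\an}$ is a cofibration. It is therefore equivalent to the order complex of $P'$, naturally in $P'$. We conclude by taking the colimit over $P'$.
\end{proof}

\section{The Deligne--Lusztig reduction up to homotopy}\label{red}

Let $\breve F$ be the completed maximal unramified extension of $F$ and $\sigma$ its Frobenius. We fix a $\sigma$-stable alcove $\al$ in a $\sigma$-stable apartment of the reduced building of $G(\breve F)$, with Iwahori subgroup $I$. We write the Iwahori--Weyl group as $\widetilde W=W\rtimes\Omega$. Here $W$ is the affine Weyl group, with simple reflections $S$, length function $\ell$ and Bruhat order $\leq$, and $\Omega$ is the stabilizer of $\al$. A subset $\Sigma\subset S$ is \emph{spherical} if the group $W_\Sigma$ that it generates is finite. It then defines a parahoric subgroup $P_\Sigma\supset I$.

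We write $*$ for the Demazure product on $\widetilde W$. It is the associative product for which $w*s=\max(w,ws)$ if $s\in S$, and $w*w'=ww'$ if the lengths add. It is monotone in both variables. An element of $W$ lies below $s_1*\dots*s_r$ if and only if it has a reduced expression which is a subword of $(s_1,\dots,s_r)$.

Let $G(\breve F)^1=IWI$ and let $\Fl=G(\breve F)^1/I$ be the neutral component of the perfect affine flag variety. It is an ind-variety \cite{pr,zhu,bs}, whose $k$-points are the chambers of the building. We put $\inv(gI,g'I)=w$ if $g^{-1}g'\in IwI$.

\begin{assu}\label{assub}
We fix $\tau\in\Omega$, a lift $\dot\tau$ of it, and an element $b\in G(\breve F)^1\dot\tau$.
\end{assu}

The formula $\psi(gI)=b\sigma(g)\dot\tau^{-1}I$ defines an endomorphism of $\Fl$ over $k$. It is an automorphism, since $\Fl$ is perfect. We have $\inv(\psi c,\psi c')=\delta(\inv(c,c'))$, where $\delta$ is the automorphism $w\mapsto\tau\sigma(w)\tau^{-1}$ of $(W,S)$. For $Z\subset W$ we put
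$$
X_Z=\{c\in\Fl\colon\inv(c,\psi c)\in Z\}.
$$
This is a closed ind-subvariety if $Z$ is a lower set for the Bruhat order. The meaning of $X_w$, $X_{\leq w}$ and $X_{<w}$ is the obvious one. We let $\supp_\delta(w)$ be the smallest $\delta$-stable subset $\Sigma$ of $S$ with $w\in W_\Sigma$.

\begin{dfn}
An element $w\in W$ is \emph{negligible} if $X_{<w}\subset X_{\leq w}$ is an equivalence.
\end{dfn}

For a word $\bw=(s_1,\dots,s_r)$ in $S$, not necessarily reduced, we put
$$
X(\bw)=\{(c_0,\dots,c_r)\in\Fl^{r+1}\colon\inv(c_{i-1},c_i)\leq s_i,\ c_r=\psi c_0\}.
$$
We let $\partial X(\bw)$ be the closed locus where $c_{i-1}=c_i$ for some $i$. The map $(c_0,\dots,c_r)\mapsto(c_1,\dots,c_r,\psi c_1)$ is an isomorphism
\begin{equation}\label{shift}
X(s_1,\dots,s_r)\cong X(s_2,\dots,s_r,\delta(s_1))
\end{equation}
which identifies the two boundaries.

\begin{prop}\label{bs}
If $\bw$ is a reduced expression of $w$, the maps $X(\bw)\to X_{\leq w}$ and $\partial X(\bw)\to X_{<w}$ given by $c_0$ are equivalences. Moreover, $\Fl$ is contractible.
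\end{prop}

\begin{proof}
We forget $c_1,\dots,c_{r-1}$ one at a time. At the $j$-th step, put $x=s_1\cdots s_j$ and $s=s_{j+1}$. The conditions on $c_j$ are $\inv(c_0,c_j)\leq x$ and $\inv(c_j,c_{j+1})\leq s$, and they are replaced by $\inv(c_0,c_{j+1})\leq xs$.

The chambers $c$ with $\inv(c,c_{j+1})\leq s$ form a projective line. On this line $\inv(c_0,c)$ takes a value $v$ at one rational point, and the value $vs>v$ elsewhere. The lifting property of the Bruhat order gives $v\leq x$. Each fiber is therefore a point or a projective line, and Proposition \ref{vietoris} applies at each step. As $\bw$ is reduced, $\partial X(\bw)$ is the inverse image of $X_{<w}$. This proves the first claim.

Now drop the condition $c_r=\psi c_0$ and fix $c_0$ instead. The same argument shows that a Schubert variety is equivalent to an iterated $\PP^1$-bundle, which is contractible by Proposition \ref{vietoris}. Finally, $\Fl$ is the filtered union of its Schubert varieties.
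\end{proof}

We will detect negligible elements by comparing two growth rates. The first one is used in \cite{he-gen} to compute generic Newton points.

\begin{dfn}
For $w\in W$ we put $w^{*n}=w*\delta(w)*\dots*\delta^{n-1}(w)$. We define
$$
h(w)=\lim_{n\to\infty}\frac{\ell(w^{*n})}{n},\qquad h(b)=\lim_{n\to\infty}\frac{\ell(\inv(c,\psi^nc))}{n},
$$
where $c\in\Fl(k)$. Both limits exist by subadditivity. The second one is the translation length of $b\sigma$ for the gallery distance, so it depends only on the $\sigma$-conjugacy class of $b$.
\end{dfn}

We recall a theorem of He and Nie. An element $x\in W$ is \emph{straight} if the product $x_n=x\delta(x)\cdots\delta^{n-1}(x)$ has length $n\ell(x)$ for all $n$.

\begin{thm}[{\cite{hn}, see also \cite[Theorem 2.3]{he}}]\label{henie}
Let $w\in W$. There is a sequence of moves $y\mapsto sy\delta(s)$ with $s\in S$, none of which increases the length, leading from $w$ to an element $ux$ of the following form. For some spherical $\Sigma\subset S$ one has $u\in W_\Sigma$, the element $x$ is straight and minimal in $W_\Sigma xW_{\delta(\Sigma)}$, and $x\delta(\Sigma)x^{-1}=\Sigma$.
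\end{thm}

\begin{thm}\label{negl}
If $h(w)\neq h(b)$, then $w$ is negligible.
\end{thm}

\begin{proof}
We argue by induction on $\ell(w)$, and then on the number of moves in Theorem \ref{henie}. Multiplying by one letter changes the length of a Demazure product by at most one. Hence the Demazure products of the two words in \eqref{shift} have the same value of $h$.

Suppose first that $w=ux$ has the final form. Then $P_\Sigma xI=IxP_{\delta(\Sigma)}$. As $x$ is straight, we get
$$
IwI\cdot I\delta(w)I\cdots I\delta^{n-1}(w)I\subset P_\Sigma x_nI.
$$
Thus $w^{*n}\in W_\Sigma x_n$ and $h(w)=\ell(x)$. A point $c\in X_w(k)$ would also satisfy $\inv(c,\psi^nc)\in W_\Sigma x_n$, giving $h(b)=\ell(x)$. So $X_w$ is empty and $w$ is negligible.

Otherwise, let $w'=sw\delta(s)$ be the result of the first move, and put $t=\delta(s)$. Suppose that $\ell(w')=\ell(w)$. Then $w'=w$, or $sw<w$, or $wt<w$. In the last two cases, $w$ and $w'$ have reduced expressions $(s,\bv)$ and $(\bv,t)$ in some order. Hence $h(w')=h(w)$, and $w'$ is negligible by induction. So is $w$, by \eqref{shift} and Proposition \ref{bs}.

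Suppose finally that $\ell(w')=\ell(w)-2$, so that $w$ has a reduced expression $(s,\bv,t)$, say of length $r$. Put $E=X(\bv,t,t)$ and $B=X(\bv,t)$. By \eqref{shift} and Proposition \ref{bs}, it suffices to show that $\partial E\subset E$ is an equivalence. The word $(\bv,t)$ is a reduced expression of $sw$, which is also the Demazure product of $(\bv,t,t)$. Hence $h(sw)=h(w)$, and $\partial B\subset B$ is an equivalence by induction.

Forgetting $c_{r-1}$ defines a $\PP^1$-bundle $f\colon E\to B$. It has two sections $e_1$ and $e_2$, given by $c_{r-1}=c_{r-2}$ and $c_{r-1}=c_r$. Let $B'\subset B$ be the locus where $c_{i-1}=c_i$ for some $i\leq r-2$, and put $A=e_1(B)\cup f^{-1}(B')$. Then
$$
\partial E=A\cup e_2(B),\qquad A\cap e_2(B)=e_2(\partial B).
$$
By Proposition \ref{vietoris}, the inclusions $e_1(B')\subset f^{-1}(B')$ and $e_1(B)\subset E$ are equivalences. Applying Proposition \ref{glue}(i) twice, we find that $e_1(B)\subset A$ and $A\subset\partial E$ are equivalences. Therefore $\partial E\subset E$ is one as well.
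\end{proof}

The next statement shows that Theorem \ref{negl} applies to almost every element.

\begin{prop}\label{growth}
There are integers $m,e\geq1$, depending only on $(W,S)$, with the following properties.
\begin{enumerate}[(i)]
\item Suppose that the projection of $w$ to an irreducible factor $W'$ of $W$ has length at least $Nm$. Then $w$ lies above every element of $W'$ of length at most $N$, and $h(w)\geq N/e$.
\item If $\supp_\delta(w)$ is not spherical, then $h(w)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e$ be the order of the automorphism group of $(W,S)$. Take $m$ larger than the length of every element of every finite $W_\Sigma$. A reduced word of length $m$ in $W'$ then contains all the simple reflections of $W'$. A word containing $N$ disjoint such blocks contains every word of length $N$ in these reflections as a subword. This gives the first claim of (i). For the same reason, $w^{*ne}$ lies above all elements of $W'$ of length $nN$. As $W'$ is infinite, we get $h(w)\geq N/e$.

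In (ii), the element $w^{*e}$ involves all the simple reflections of some factor $W'$. The same argument gives $\ell(w^{*ne})\geq n$.
\end{proof}

\section{Admissible sets and finite parabolic subgroups}\label{adm}

Let $t^\mu\in\widetilde W$ be the translation attached to a dominant representative of $\mu$. We write its conjugates as $t^\lambda$, with $\lambda$ in a finite set $\Lambda$. They all have the same length and lie in one coset $W\tau$, and from now on $\tau\in\Omega$ denotes this element. The admissible set is
$$
\Adm(\mu)=\{w\in\widetilde W\colon w\leq t^\lambda\text{ for some }\lambda\in\Lambda\}.
$$
We fix a $\sigma$-stable spherical subset $K\subset S$ and consider the finite lower set
$$
Z=W_K\Adm(\mu)W_K\tau^{-1}\subset W.
$$
The aim of this section is to prove the following result. For $K=\emptyset$, its first part is a case of a theorem of He and Yu \cite{hy} on the fibers of maps between local models. We give a direct proof.

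\begin{prop}\label{max}
For every spherical $\Sigma\subset S$, the set $Z\cap W_\Sigma$ has a greatest element $z_\Sigma$. If $\Sigma$ is $\delta$-stable and $\mu$ is non-central on every $F$-simple factor of $G_{\mathrm{ad}}$, then $\supp_\delta(z_\Sigma)=\Sigma$.
\end{prop}

Fix a Weyl chamber $C$. It determines a positive side of each wall, and a dominant element $\lambda_+\in\Lambda$. For $y,y'\in\widetilde W$ we write $y\preceq y'$ if $t^\eta y\leq t^\eta y'$ for all translations $\eta$ deep enough in $C$. This order is invariant under left multiplication by translations. For $s\in S$, we have $y\prec ys$ if and only if $ys\al$ lies on the positive side of the wall separating it from $y\al$.

We put $y\star w=t^{-\eta}(t^\eta y*w)$ for $\eta$ deep in $C$. This does not depend on $\eta$, since $y\star s$ is the larger of $y$ and $ys$ for $\preceq$. It is a right action of the monoid $(\widetilde W,*)$, monotone in both variables, which commutes with left multiplication by translations. The next statement is one half of the description of $\Adm(\mu)$ by obtuse cones in \cite{hh}.

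\begin{prop}\label{cone}
We have $y\star t^\lambda\preceq t^{\lambda_+}y$ for all $y\in\widetilde W$ and $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
Define $d\in\Lambda$ by $yt^\lambda=t^dy$. We use descending induction on $d$ for the dominance order. If $d=\lambda_+$, a minimal gallery from $y\al$ to $y\al+d$ crosses each wall towards its positive side. Hence $y\star t^\lambda=t^{\lambda_+}y$.

Suppose that $d$ is not dominant. Follow a generic ray starting in $y\al$, with direction in $-C$. It gives a sequence $y=y_0\succ y_1\succ\cdots$ with $y_{i+1}=y_is_i$ and $s_i\in S$. Let $\alpha_i$ be the positive root attached to the wall between $y_i\al$ and $y_{i+1}\al$, and put $t_i=y_i^{-1}t^dy_i$. Thus $t_0=t^\lambda$ and $t_{i+1}=s_it_is_i$. We have $s_it_i<t_i$ if and only if this wall separates $y_i\al$ from $y_i\al+d$, that is, if and only if $\langle\alpha_i,d\rangle<0$. The ray meets walls in all root directions, so there is a first index $j$ for which this happens.

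For this index, $a=s_jt_j=t_{j+1}s_j$ is shorter than $t_j$ and $t_{j+1}$, so that $a<t_{j+1}$. As $y_j\star s_j=y_j$, we get
$$
y_j\star t_j=y_j\star a\preceq y_j\star t_{j+1}\preceq t^{\lambda_+}y_j.
$$
The last step is the induction hypothesis. Indeed, $y_jt_{j+1}y_j^{-1}$ is the translation by $s_{\alpha_j}(d)$, which is larger than $d$.

For $i<j$ we have $s_it_i>t_i$. Hence $s_i*t_i=s_it_i=t_{i+1}s_i=t_{i+1}*s_i$. Since $y_i=y_{i+1}\star s_i$, descending induction on $i$ gives
$$
y_i\star t_i=(y_{i+1}\star t_{i+1})\star s_i\preceq(t^{\lambda_+}y_{i+1})\star s_i=t^{\lambda_+}y_i.
$$
The case $i=0$ is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{max}]
For $w\in W$, delete from a reduced expression of $w$ the letters outside $\Sigma$, and let $\pi(w)$ be the Demazure product of the rest. By the subword property, $\pi(w)$ is the greatest element of $W_\Sigma$ below $w$, and $\pi(w*w')=\pi(w)*\pi(w')$.

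Choose a point $x_0$ in the closure of $\al$ fixed by $W_\Sigma$, and a generic point $x_1\in\al$. Let $C$ be the Weyl chamber containing $x_0-x_1$. Then $\al$ lies on the negative side of every wall through $x_0$. For $u\in W_\Sigma$, a minimal gallery from $\al$ to $u\al$ crosses only such walls. Hence $1\star u\tau=u\tau$, and for $\eta$ deep in $C$ the lengths add in both products $t^\eta\cdot u\tau$ and $t^\eta\cdot t^{\lambda_+}$.

Suppose that $u\tau\leq t^\lambda$. Proposition \ref{cone} gives $u\tau\preceq1\star t^\lambda\preceq t^{\lambda_+}$, that is $t^\eta u\tau\leq t^\eta t^{\lambda_+}$. As the lengths add, the lifting property lets us cancel $t^\eta$ one letter at a time. We obtain $u\tau\leq t^{\lambda_+}$. This shows that
$$
\pi(t^\lambda\tau^{-1})\leq\pi(t^{\lambda_+}\tau^{-1})\qquad\text{for all }\lambda\in\Lambda.
$$
Let $w_K$ be the longest element of $W_K$. The lower set $Z$ is generated by the elements $w_K*(t^\lambda\tau^{-1})*(\tau w_K\tau^{-1})$. Among their images under $\pi$, the one with $\lambda=\lambda_+$ is the greatest. This proves the first claim.

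For the second claim, it suffices to show that each $\delta$-orbit in $S$ meets $Z$. By hypothesis, such an orbit meets a connected component $S'$ of $S$ such that $t^\mu$ acts non-trivially on the corresponding factor of the apartment. We show that $S'\subset Z$. Let $T$ be the set of all conjugates, by powers of $\tau$, of the simple reflections occurring in $t^\mu\tau^{-1}$. Conjugation by $\tau$ preserves $\Adm(\mu)$, so $T\subset Z$. If $T$ did not contain $S'$, then $t^\mu\in W_T\tau$ would stabilize a facet in that factor of the apartment. This is impossible for a non-trivial translation.
\end{proof}

\section{The contractibility theorem}\label{main}

We recall that
$$
X(\mu,b)_K=\{gP_K\in G(\breve F)/P_K\colon g^{-1}b\sigma(g)\in P_K\Adm(\mu)P_K\}.
$$
We assume that it is not empty. It is the disjoint union of its intersections with the connected components of $G(\breve F)/P_K$, and we study one non-empty intersection $X^0$. After replacing $b$ by a $\sigma$-conjugate, we may assume that $X^0$ lies in the neutral component. Assumption \ref{assub} then holds, and the inverse image of $X^0$ in $\Fl$ is $X_Z$.

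The projection from $\Fl$ to the partial flag variety is trivial over each Schubert cell, with fiber the finite-dimensional flag variety $P_K/I$. By Proposition \ref{vietoris}, the map $X_Z\to X^0$ is an equivalence.

\begin{thm}\label{basic}
If $b$ is basic, the connected components of $X(\mu,b)_K^{\an}$ are contractible. If moreover $\mu$ is non-central on every $F$-simple factor of $G_{\mathrm{ad}}$, then $X^0$ is contractible.
\end{thm}

\begin{proof}
The element $\dot\tau$ is basic and has the same Kottwitz invariant as $b$, so the two are $\sigma$-conjugate. The components of $G(\breve F)/P_K$ which meet $X(\mu,\dot\tau)_K$ are indexed by elements of $\Omega^\sigma$. The $\sigma$-centralizer $J(F)$ of $\dot\tau$ surjects onto $\Omega^\sigma$, by Lang's theorem for $I$. We may therefore assume that $b=\dot\tau$, with $X^0$ still in the neutral component. Then $\psi$ is the Frobenius of $J$. It fixes $\al$, so that $h(b)=0$.

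An $F$-simple factor on which $\mu$ is central contributes a discrete direct factor to $X^0$, namely the set of Frobenius-fixed points of its partial flag variety. It is thus enough to prove the second claim.

Let $Z'\subset Z$ be the lower set of elements $w$ for which $\supp_\delta(w)$ is spherical. The other elements of $Z$ are negligible, by Proposition \ref{growth}(ii) and Theorem \ref{negl}. We add them to $Z'$ one at a time, in order of increasing length. Proposition \ref{glue}(i) shows that $X_{Z'}\subset X_Z$ is an equivalence.

A \emph{residue} of spherical type $\Sigma$ is a subvariety $gP_\Sigma/I$ of $\Fl$, that is, the set of chambers containing a given facet. Let $P$ be the poset of $\psi$-stable residues. Their types are $\delta$-stable, and a non-empty intersection of two of them is again in $P$. The reduced building of $J(F)$ is the fixed locus of $\psi$ in that of $G(\breve F)$, so $P$ is opposite to its poset of facets. In particular, the order complex of $P$ is contractible.

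For $R\in P$ of type $\Sigma$, Proposition \ref{max} gives
$$
X_Z\cap R=\{c\in R\colon\inv(c,\psi c)\leq z_\Sigma\}\subset X_{Z'}.
$$
Here $R$ is the perfection of the flag variety of a connected reductive group over $\F_q$, with Frobenius $\psi$ and Weyl group $W_\Sigma$. Let $\bw$ be a reduced expression of $z_\Sigma$. By the proof of Proposition \ref{bs}, $X_Z\cap R$ is equivalent to its inverse image in $X(\bw)$. This inverse image is the perfection of the smooth projective compactification of a Deligne--Lusztig variety \cite[Section 9]{dl}. It is irreducible because $\supp_\delta(z_\Sigma)=\Sigma$, see \cite{br}. Hence $X_Z\cap R$ is contractible by Proposition \ref{known}(ii).

If $\inv(c,\psi c)\in W_\Sigma$ with $\Sigma$ spherical and $\delta$-stable, the residue of type $\Sigma$ through $c$ is $\psi$-stable. So the varieties $X_Z\cap R$ cover $X_{Z'}$. A bounded set meets only finitely many of them, since a bounded subset of a partial affine flag variety has finitely many $\F_q$-points. By Proposition \ref{glue}(ii), $X_{Z'}$ is contractible. So are $X_Z$ and $X^0$.
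\end{proof}

We now turn to the cases in which $b$ need not be basic.

\begin{thm}\label{large}
There is an integer $N$, depending only on $G$ and the $\sigma$-conjugacy class of $b$, with the following property. If the projection of $t^\mu\tau^{-1}$ to each irreducible factor of $W$ has length at least $N$, then $X^0$ is contractible.
\end{thm}

\begin{proof}
By Proposition \ref{growth}(i), the elements $w$ with $h(w)=h(b)$ have length bounded in terms of $(W,S)$ and $h(b)$. By the same statement, they all lie below $t^\mu\tau^{-1}$ if $N$ is large. Every element outside $Z$ is then negligible, by Theorem \ref{negl}. Hence $X_Z\subset X_{Z''}$ is an equivalence for every finite lower set $Z''\supset Z$. Every bounded subset of $\Fl$ lies in some $X_{Z''}$, so $X_Z\subset\Fl$ is an equivalence. We conclude by Proposition \ref{bs}.
\end{proof}

The last case concerns the moduli spaces of $p$-divisible groups, with or without a principal polarization. Their connected components were determined in \cite{vieh,vieh-pol}.

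\begin{thm}\label{pdiv}
Let $G$ be $\GL_n$ or $\GSp_{2g}$ over $\Q_p$, let $\mu$ be minuscule and let $K$ be hyperspecial. For every $b$, the connected components of $X(\mu,b)_K^{\an}$ are contractible.
\end{thm}

\begin{proof}
After a central twist, the variety parametrizes the Dieudonn\'e lattices in an isocrystal with slopes in $[0,1]$. These are the lattices stable under $\mathsf F=b\sigma$ and $\mathsf V=p\mathsf F^{-1}$. In the symplectic case they are also required to be self-dual up to a scalar. Such a lattice is the direct sum of its \'etale, multiplicative and local-local parts, and the first two vary in discrete sets. We may therefore assume that the slopes lie in $(0,1)$.

Then $\mathsf F$ and $\mathsf V$ are nilpotent on every subquotient $M$ of finite length, over any perfect extension of $k$. In particular they vanish if $M$ has length one. If $M\neq0$, the spaces $M/(\mathsf FM+\mathsf VM)$ and $\ker\mathsf F\cap\ker\mathsf V$ are non-zero. So the stable submodules of $M$ of colength one form a non-empty projective space, and the same holds for those of length one.

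Let $G=\GL_n$. Fix a Dieudonn\'e lattice $L_0$, and let $Q_d$ be the variety of Dieudonn\'e lattices of colength $d$ in $L_0$. Consider the variety of pairs $L'\subset L$ with $L\in Q_d$ and $L'\in Q_{d+1}$. Its two projections have projective spaces as fibers: take $M=L/pL$ and $M=L_0/L'$. By Proposition \ref{vietoris}, $Q_d^{\an}$ and $Q_{d+1}^{\an}$ are homotopy equivalent. As $Q_0$ is a point, all the $Q_d$ are contractible. The Dieudonn\'e lattices of a given volume form the increasing union of the varieties $p^{-j}Q_{d+jn}$, which is therefore contractible.

Let $G=\GSp_{2g}$. After rescaling the form, it suffices to consider the lattices with $L=L^\vee$. Fix one of them, $L_0$, and put $L_1=p^jL_0$. For $0\leq d\leq2gj$, let $Q_d$ be the variety of Dieudonn\'e lattices $L$ with $L_1\subset L\subset L^\vee$ and $L/L_1$ of length $d$. Consider the pairs $L\subset L'$ with $L\in Q_d$ and $L'\in Q_{d+1}$. The fiber over $L'$ is a projective space, by taking $M=L'/L_1$. So is the fiber over $L$, by taking $M=L^\vee/L$: the condition $L'\subset L'^\vee$ is automatic because the form is alternating. Hence all the $Q_d$ are contractible. For $d=2gj$ we obtain the self-dual lattices containing $p^jL_0$, and we conclude by letting $j$ grow.
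\end{proof}

\section{Basic loci and period domains}\label{appl}

We first return to the case where $b=\dot\tau$ and $\mu$ is non-central on every $F$-simple factor. We put $J(F)^1=J(F)\cap G(\breve F)^1$. For a projective $k$-scheme $Y$ and a prime $\ell\neq p$, we write $H^i(Y,\Q_\ell)_0$ for the weight-zero part of \'etale cohomology, on which Frobenius has finite order. By \cite[Theorem 1.1]{berk-tate} it is isomorphic to $H^i(Y^{\an},\Q_\ell)$.

\begin{cor}\label{quot}
Let $\Gamma\subset J(F)^1$ be a discrete torsion-free subgroup, and suppose that $X^0$ is an \'etale $\Gamma$-torsor over the perfection of a projective $k$-scheme $Y$. Then $Y^{\an}$ is a $K(\Gamma,1)$, and $H^i(Y,\Q_\ell)_0\cong H^i(\Gamma,\Q_\ell)$ for all $i$.
\end{cor}

\begin{proof}
As $X^0$ is \'etale over the perfection of $Y$, each bounded subset has a bounded open neighborhood. So $(X^0)^{\an}$ is locally compact. The elements of $J(F)^1$ which move $\al$ by at most a given distance form a compact set. Hence $\Gamma$ acts properly on $(X^0)^{\an}$, and freely since it is torsion-free.

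Some closed subvariety of $X^0$ surjects onto $Y$, so $\Gamma\backslash(X^0)^{\an}$ is compact. Its map to $Y^{\an}$ is bijective, as one checks on points with values in algebraically closed valued fields. This map is thus a homeomorphism, and Theorem \ref{basic} gives the result.
\end{proof}

\begin{exm}
By the uniformization theorem \cite[Theorem 6.30]{rz} and \cite[Section 3]{zhu}, Corollary \ref{quot} applies to each connected component $Y$ of the supersingular locus of $\mathcal A_{g,N}$. Here $\Gamma$ is a cocompact $p$-arithmetic lattice, and it is torsion-free because $N\geq3$. The ambient group is the unitary group of a quaternionic Hermitian space of dimension $g$, which has rank $r=\lfloor g/2\rfloor$ over $\Q_p$. The group $H^i(\Gamma,\Q)$ vanishes for $i>r$ because the building has dimension $r$. It vanishes for $0<i<r$ by the theorem of Garland and Casselman \cite{gar,cas}. This proves Corollary \ref{siegelin}.
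\end{exm}

Now let $F=\Q_p$ and let $(G,b,\mu)$ be a local Shimura datum, so that $\mu$ is minuscule and $b$ need not be basic. Let $\mathbf C$ be a complete algebraically closed extension of the completed maximal unramified extension of the reflex field. Let $\mcF$ be the flag variety of $\mu$ over $\mathbf C$. The period domain is the admissible locus $\mcF^a$, an open subset of the $\mathbf C$-analytic space $\mcF^{\an}$ whose formation commutes with extension of $\mathbf C$. By \cite[Theorem 1.1]{gl}, it is connected and dense for every such field $\mathbf C$.

\begin{thm}\label{period}
The space $\mcF^a$ is contractible.
\end{thm}

\begin{proof}
We use the contraction of \cite[Section 6.1]{berk}. Choose a split reductive model of $G_{\mathbf C}$. For $t\in[0,1]$ let $G_t$ be its congruence subgroup of radius $t$. This is the origin for $t=0$, a closed polydisc for $0<t<1$, and the generic fiber of the formal completion of the model for $t=1$. It has a unique Shilov point over every extension of $\mathbf C$.

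For $x\in\mcF^{\an}$ with completed residue field $H$, let $x_t\in\mcF^{\an}$ be the image of the Shilov point $\xi$ of $G_{t,H}$ under the orbit map of $x$. The map $(x,t)\mapsto x_t$ is continuous, $x_0=x$, and $x_1$ is the Gauss point of $\mcF$. It suffices to show that $x_t\in\mcF^a$ for all $t>0$.

Let $H'$ be a complete algebraically closed extension of the completed residue field of $\xi$, and let $g\in G_t(H')$ be the tautological point. Let $f$ be a non-zero function on $G_{t,H}$ and let $g'$ lie in the open polydisc of radius $t$ around $g$. Then
$$
|f(g')-f(g)|<\|f\|_{\sup}=|f(g)|.
$$
So this open polydisc maps to $\xi$. The orbit map $G_{H'}\to\mcF_{H'}$ is smooth, hence open on analytic spaces. The inverse image of $x_t$ in $\mcF_{H'}^{\an}$ therefore has non-empty interior. By density it meets $\mcF_{H'}^a$, and hence $x_t\in\mcF^a$.
\end{proof}

\begin{rmk}
We expect the conclusion of Theorem \ref{mainin} to hold for all $(G,\mu,b,K)$, but we have not proved it. Theorem \ref{negl} is valid for every $b$. What is missing for non-basic $b$ and small $\mu$ is a description of the elements $w\in Z$ with $h(w)=h(b)$ which could replace Proposition \ref{max}.
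\end{rmk}

\end{document}
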